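\documentclass[11pt,oneside,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumptions}{Assumptions}
\numberwithin{equation}{section}

\newcommand{\G}{\mathcal G}
\newcommand{\T}{{\mathbb T_d}}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\rot}{\mathrm o}
\newcommand{\one}{\boldsymbol 1}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{\bf\large LEVEL-SET PERCOLATION OF THE GAUSSIAN FREE FIELD ON REGULAR EXPANDERS: SMALL COMPONENTS AND THE CRITICAL WINDOW}
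\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the level sets of the zero-average Gaussian free field on $d$-regular expanders with $N$ vertices, where $d\ge3$ is fixed. Let $h_\star$ be the critical level of the free field on the $d$-regular tree. Assuming that balls of some diverging radius contain at most one cycle, we prove that at every level $h\ne h_\star$ the largest non-giant component has size of order $\ln N$. Below $h_\star$ the best previous bound on deterministic graphs was $o(N)$, and the logarithmic bound was conjectured to fail. For the random $d$-regular graph we also treat the critical level. At the levels $h_\star-\theta N^{-1/3}$ the largest components have size of order $N^{2/3}$. After rescaling they converge in law to the excursion lengths of a Brownian motion with parabolic drift, with explicit constants.
\end{abstract}

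\section{Introduction}

This article concerns the sizes of the connected components of the level sets of the zero-average Gaussian free field on large $d$-regular graphs, $d\ge3$. Ab\"acherli and \v Cern\'y \cite{AC2} showed that on locally tree-like expanders these sizes undergo a phase transition at the critical level of the infinite $d$-regular tree. We determine the order of the largest non-giant component on both sides of the transition, under a weaker geometric assumption. For random regular graphs we also find the scaling limit at the transition.

We work with a sequence of graphs $(\G_n)_{n\ge1}$ subject to the following conditions. The spectral gap is the smallest non-zero eigenvalue of $I-P$, where $P$ is the transition matrix of simple random walk.

\begin{assumptions}
There are $\beta>0$ and sequences $N_n\to\infty$, $r_n\to\infty$ such that
\begin{align}
&\parbox{12cm}{$\G_n$ is simple, connected and $d$-regular, with $N_n$ vertices and spectral gap at least $\beta$;}\label{A1}\\
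&\parbox{12cm}{no ball of radius $r_n$ in $\G_n$ contains more than one cycle.}\label{A2}
\end{align}
\end{assumptions}

\noindent The setting of \cite{AC2} is the case $r_n=\lfloor\alpha\log_{d-1}N_n\rfloor$ with $\alpha>0$. Here $r_n$ may diverge arbitrarily slowly, so all expanders of diverging girth are covered. Call a vertex \emph{$R$-treelike} if the ball of radius $R$ around it induces a tree. For some statements \eqref{A2} can be weakened further to
\begin{equation}\label{A3}
\text{for every $R$, all but $o(N_n)$ vertices of $\G_n$ are $R$-treelike.}
\end{equation}

Let $\Psi$ be the zero-average Gaussian free field on $\G_n$ (see Section~\ref{s:finite}). We write $\C^h_{\max}$ and $\C^h_{\sec}$ for the largest and second largest components of the level set $E^{\ge h}=\{x:\Psi(x)\ge h\}$. Let $\eta(h)$ be the probability that the root of the $d$-regular tree $\T$ lies in an infinite component of the level set above $h$ of the free field on $\T$, and let $h_\star=\inf\{h:\eta(h)=0\}$.

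The main results of \cite{AC2} are that, with high probability, $|\C^h_{\max}|=O(\ln N_n)$ if $h>h_\star$, while a positive fraction of the vertices lies in components of size at least $N_n^{c}$ if $h<h_\star$. For $h<h_\star$ and the same graphs, \v Cern\'y \cite{Ce} then proved that $|\C^h_{\max}|/N_n\to\eta(h)$ and $|\C^h_{\sec}|=o(N_n)$; he also notes that the assumptions can be slightly relaxed. For the uniformly random regular graph, Conchon-Kerjan \cite{CK} obtained the giant component and showed that $|\C^h_{\sec}|$ is of order $\ln N_n$. He conjectured that the assumptions of \cite{AC2} do not suffice for the latter conclusion. At $h=h_\star$, precise results are available on the tree \cite{CL}, but we know of none on the order of $|\C^{h_\star}_{\max}|$ on finite graphs.

Our first two results (Theorems~\ref{t:sub} and~\ref{t:super}) say that under \eqref{A1} and \eqref{A2}, with high probability,
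\begin{align}
&\text{if $h>h_\star$, then $c\ln N_n\le|\C^h_{\max}|\le C\ln N_n$;}\label{R1}\\
&\text{if $h<h_\star$, then $|\C^h_{\max}|=(\eta(h)+o(1))N_n$ and $c\ln N_n\le|\C^h_{\sec}|\le C\ln N_n$.}\label{R2}
\end{align}
The constants depend only on $d$, $\beta$ and $h$. In particular, the conjecture of \cite{CK} is false. The asymptotics of the giant component and its uniqueness need only \eqref{A1} and \eqref{A3}. The upper bounds come from exponential tail estimates that hold on every regular expander, for those components in which most vertices are treelike.

Our third result (Theorem~\ref{t:crit}) is that on the uniformly random $d$-regular graph with $N$ vertices, under the joint law of graph and field,
\begin{equation}\label{R3}
\parbox{12cm}{at level $h_\star-\theta N^{-1/3}$, the ordered component sizes divided by $\mathfrak aN^{2/3}$ converge in law to the ordered lengths of the excursions of $B(u)+\mathfrak b\theta u-u^2/2$ above its running minimum.}
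\end{equation}
Here $\theta\in\mathbb R$, $B$ is a standard Brownian motion, and $\mathfrak a,\mathfrak b>0$ are explicit. This is the limit found by Aldous \cite{Al} for the Erd\H os--R\'enyi graph. We do not prove \eqref{R3} for deterministic graphs; see Remark~\ref{r:open}.

For comparison, consider Bernoulli percolation on expanders. The giant component was constructed in \cite{ABS}. The second largest component can have polynomial size when the girth is large but bounded \cite{KLS}, and it is logarithmic when the girth is at least a large multiple of $\ln\ln N$ \cite{DK}. The critical window on random regular graphs is described in \cite{NP}. For the free field on the \emph{metric graph} of an expander, Goswami and Pal \cite{GP1,GP2} recently obtained critical components of order $N^{2/3}$ and a logarithmic bound on the second largest supercritical component. That is a different percolation model, with critical level $0$. Their proofs use a martingale attached to the continuous exploration of the metric graph, which is not available here.

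We next describe the proofs. Above $h_\star$, we extract from a large component many well separated paths. The covariance of $\Psi$ on their union is close, as a quadratic form, to that of independent copies of the field on the tree. A union bound then suffices.

Below $h_\star$ we play two estimates against each other. Call a vertex \emph{rich} if its component grows substantially within a fixed number of steps. By expansion, a component that is not of linear size has a good chance of having many rich vertices just outside it. On the other hand this is exponentially unlikely: the component can be joined to some of these vertices in very many ways, and the resulting configurations nearly determine what was done. The idea of counting contacts between a finite cluster and large clusters, and of comparing them with bridges, comes from the work of Hermon and Hutchcroft \cite{HH} on Bernoulli percolation; see also \cite{DERST}. Our argument uses no sprinkling and no Markov property of the field.

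In the critical window we follow the scheme of \cite{Al,NP}, weighting the vertices by the eigenfunction introduced by Sznitman \cite{Sz}. The difficulty is that the law of each exploration step is needed up to an error $o(N^{-1/3})$, which is finer than what the local couplings of \cite{AC2,CK} provide. We therefore reveal the whole field first and explore the graph afterwards. The law of a step is computed by switching two edges, a classical device for random regular graphs (see \cite{Wo}). This works because a switching barely changes the determinant that normalises the law of the field.

Section~\ref{s:not} collects notation, results on the tree, and elementary estimates on finite graphs. Sections~\ref{s:sub}, \ref{s:super} and~\ref{s:crit} contain the precise statements and the proofs of \eqref{R1}, \eqref{R2} and \eqref{R3}, respectively.

\section{Notation and known results}\label{s:not}

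We identify a graph with its vertex set. We write $B(A,r)$ for the set of vertices within distance $r$ of $A$, $S(x,r)$ for the sphere of radius $r$ around $x$, and $\partial A=B(A,1)\setminus A$. We often use that $|B(x,r)|\le d^{r+1}$. The number of vertices of $A$ that are not $R$-treelike is denoted by $\cyc_R(A)$. Inequalities between symmetric matrices are meant in the sense of quadratic forms. Positive constants $c,C$ may change from line to line and may depend on $d$, $\beta$ and $h$. Further dependence is indicated or stated.

\subsection{The free field on the regular tree}

Put $\rho=1/(d-1)$ and $\sigma^2=(d-1)/(d-2)$. The free field $\varphi$ on $\T$ is the centred Gaussian field with covariance $g_\T(x,y)=\sigma^2\rho^{\dist(x,y)}$, the Green function of simple random walk. Let $\C_\rot^h$ be the component of the root $\rot$ in $\{\varphi\ge h\}$.

We write $\nu$ for the law $\mathcal N(0,\sigma^2)$ and for its density. Let $K(a,\cdot)$ be the density of $\mathcal N(\rho a,\frac d{d-1})$, and $KF(a)=\int K(a,v)F(v)\,dv$. Along a geodesic, $\varphi$ is a stationary reversible Markov chain with marginal $\nu$ and kernel $K$. Let $\lambda_h$ be the norm on $L^2(\nu)$ of the operator $L_h=(d-1)\one_{[h,\infty)}K\one_{[h,\infty)}$. We use the following results.
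\begin{itemize}
\item[(T1)] \cite{Sz} The map $h\mapsto\lambda_h$ is a decreasing homeomorphism from $\mathbb R$ onto $(0,d-1)$. Moreover $\lambda_{h_\star}=1$ and $0<h_\star<\infty$. There is a unique $\chi\ge0$ of unit norm with $L_{h_\star}\chi=\chi$. It is continuous on $[h_\star,\infty)$ and vanishes elsewhere.
\item[(T2)] \cite{AC1} One has $ca\le\chi(a)\le Ca$ for $a\ge h_\star$.
\item[(T3)] \cite{AC1} Let $\mathbb T_d^+$ be the component of $\rot$ after one edge at $\rot$ is deleted. For $h<h_\star$,
\[\lim_{r\to\infty}\PP\big[|\C_\rot^h\cap\mathbb T^+_d\cap S(\rot,r)|\ge\lambda_h^r/r^2\big]=\PP\big[|\C_\rot^h\cap\mathbb T_d^+|=\infty\big]>0.\]
\item[(T4)] \cite{CL} One has $\eta(h_\star)=0$.
\end{itemize}
The event on the left of (T3) forces $\C^h_\rot\cap\mathbb T_d^+$ to reach distance $r$. Hence its symmetric difference with the event on the right has probability tending to zero. Taking the union over the $d$ choices of $\mathbb T_d^+$, we get for $h<h_\star$ and every $M$
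\begin{equation}\label{growth}
\lim_{r\to\infty}\PP\big[|\C_\rot^h|=\infty,\ |\C_\rot^h\cap S(\rot,r)|<Mr\big]=0.
\end{equation}

\subsection{The zero-average field on a finite expander}\label{s:finite}

A \emph{$\beta$-expander} is a finite simple connected $d$-regular graph $\G$ with spectral gap at least $\beta$. We may assume $\beta\le1$, and we write $N=|\G|$. Put $\Delta=I-P$ and $Q=(I+P)/2$, and let $\Pi$ be the orthogonal projection on constants. The field $\Psi$ has density proportional to $\exp(-\frac12\langle\psi,\Delta\psi\rangle)$ on the hyperplane $\{\sum_x\psi(x)=0\}$. Its covariance $G$ is the zero-average Green function, and
\begin{equation}\label{green}
G=\frac12\sum_{j\ge0}(Q^j-\Pi),\qquad 0\le Q^j-\Pi\le\Big(1-\frac\beta2\Big)^jI,\qquad \frac12(I-\Pi)\le G\le\frac1\beta I.
\end{equation}
On the tree one has likewise $g_\T=\frac12\sum_jQ_\T^j\ge\frac12I$, with $Q_\T\ge0$ and $\|Q_\T\|<1$. We denote by $\C_x$ the component of $x$ in $E^{\ge h}$.

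Testing $\Delta$ against an indicator function gives
\begin{equation}\label{expand}
|B(A,1)|\ge(1+\beta/2)|A|\qquad\text{if }|A|\le N/2.
\end{equation}
A centred Gaussian vector $Z\in\mathbb R^m$ with covariance at most $I/\beta$ satisfies
\begin{equation}\label{chisq}
\EE\exp(\beta|Z|^2/4)\le2^{m/2}.
\end{equation}
At most $(ed)^k$ connected sets of size $k$ contain a given vertex. So for each $\ell$ there is $c_1(\ell)$ such that
\begin{equation}\label{l2}
\PP\Big[|\C_x|=k,\ \sum_{y\in B(\C_x,\ell)}\Psi(y)^2>c_1(\ell)k\Big]\le e^{-k}\qquad\text{for all }x,k.
\end{equation}

The next lemma is a soft version of the couplings in \cite{AC2,Ce}.

\begin{lemma}\label{l:local}
Fix $r$ and let $R\to\infty$. Uniformly over $\beta$-expanders and $R$-treelike vertices $x$, the law of $\Psi$ on $B(x,r)$ converges in total variation to that of $\varphi$ on $B(\rot,r)$. For two $R$-treelike vertices at distance larger than $R$, the joint law converges in the same sense to that of two independent copies.
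\end{lemma}
\begin{proof}
For $j\le R-2r$, the entries of $Q^j$ within one ball agree with those of $Q_\T^j$, and the entries between the two balls vanish. Since $N\ge2^R$, \eqref{green} shows that the covariances converge. The limiting covariance is non-degenerate.
\end{proof}

\begin{lemma}\label{l:cycles}
Assume \eqref{A1} and \eqref{A2}. For all $R$ and $\delta>0$ there is $k_0$ such that, for large $n$, every connected $S\subseteq\G_n$ with $|S|\ge k_0$ satisfies $\cyc_R(S)\le\delta|S|$. In particular \eqref{A3} holds.
\end{lemma}
\begin{proof}
Put $k_0=\lceil d^{2R+1}/\delta\rceil$ and let $r_n\ge R+2k_0$. If two vertices within distance $2k_0$ are both not $R$-treelike, then their $R$-balls contain the same cycle, so their distance is at most $2R$. Among the vertices of $S$ that are not $R$-treelike, choose a maximal set $Y$ with mutual distances larger than $2R$. The balls $B(y,k_0)$, $y\in Y$, are then disjoint, and each contains at least $k_0$ vertices of $S$. Thus $\cyc_R(S)\le d^{2R+1}|Y|\le\delta|S|$.
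\end{proof}

The lower bounds in \eqref{R1} and \eqref{R2} need only the spectral gap. We split off a white noise from $\Psi$, as in \cite{DGRS,Ce}.

\begin{lemma}\label{l:lower}
Assume \eqref{A1} and let $h\in\mathbb R$. There is $c>0$ such that, with high probability, $E^{\ge h}$ has a component of size $\lfloor c\ln N_n\rfloor$.
\end{lemma}
\begin{proof}
Write $N=N_n$ and $k=\lfloor c\ln N\rfloor$. For small $c$ we can choose $\lceil\sqrt N\rceil$ connected sets $S_i$ of size $k$ such that the sets $B(S_i,1)$ are disjoint. By \eqref{green} we may write $\Psi=\Psi'+Z-\Pi Z$, where the $Z(x)$ are i.i.d.\ $\mathcal N(0,\frac12)$ and $\Psi'$ is an independent centred Gaussian field with covariance at most $I/\beta$.

By \eqref{chisq}, with high probability at least half of the indices satisfy $\sum_{B(S_i,1)}\Psi'(x)^2\le Ck$. For such $i$, consider the event that $\Psi'+Z\ge h+1$ on $S_i$ and $\Psi'+Z\le h-1$ on $\partial S_i$. Given $\Psi'$, these events are independent and have probability at least $e^{-Ck}\ge N^{-1/4}$, if $c$ is small. So with high probability one of them occurs and $|\Pi Z|<1$. The corresponding $S_i$ is a component of $E^{\ge h}$.
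\end{proof}

\section{Logarithmic components in the subcritical phase}\label{s:sub}

The purpose of this section is the following precise form of \eqref{R1}.

\begin{theorem}\label{t:sub}
Let $h>h_\star$. There are $R,\delta,c,C>0$ such that, on every $\beta$-expander and for all $x$ and $k\ge1$,
\begin{equation}\label{tail}
\PP\big[|\C_x|=k,\ \cyc_R(\C_x)\le\delta k\big]\le Ce^{-ck}.
\end{equation}
Under \eqref{A1} and \eqref{A2} one has $\PP[|\C^h_{\max}|\ge k]\le CN_ne^{-ck}$ for large $n$ and all $k$, and \eqref{R1} holds with high probability.
\end{theorem}

We first show that distant paths are nearly independent on the exponential scale. An \emph{$r$-path} is a self-avoiding path with $r$ vertices.

\begin{lemma}\label{l:paths}
For every $p>1$ there are $\ell\ge1$ and $\delta_0>0$ with the following property. Let $U$ be a union of $m$ $r$-paths which are at mutual distance larger than $\ell$ and start at $(r+\ell)$-treelike vertices. If $mr\le\delta_0N$, then
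\[\PP[U\subseteq E^{\ge h}]\le\big(p^r(\rho\lambda_{h/\sqrt p})^{r-1}\big)^m.\]
\end{lemma}
\begin{proof}
Put $G_\ell=\frac12\sum_{j\le\ell}Q^j$, and define $G_{\ell,\T}$ in the same way on the tree. There are $\varepsilon_\ell\to0$ such that
\[G_\ell-\tfrac{\ell+1}2\Pi\le G\le G_\ell+\varepsilon_\ell I,\qquad g_\T-\varepsilon_\ell I\le G_{\ell,\T}\le g_\T.\]
The restriction of $G_\ell$ to $U$ is block diagonal, and each block is the restriction of $G_{\ell,\T}$ to a geodesic with $r$ vertices. Let $\Sigma$ be the block diagonal matrix formed in the same way from $g_\T$. We have $I\le2\Sigma$ and $\Pi|_U\le\delta_0I$. Choosing $\ell$ large and then $\delta_0$ small, we obtain $p^{-1}\Sigma\le G|_U\le p\Sigma$.

The density of $\Psi|_U$ is therefore at most $p^{mr}$ times the density of $\mathcal N(0,p\Sigma)$. Under the latter law the paths carry independent copies of $\sqrt p\,\varphi$. Finally, the probability that $\varphi\ge h'$ on a geodesic with $r$ vertices is $\langle\one_{[h',\infty)},(\rho L_{h'})^{r-1}\one_{[h',\infty)}\rangle_\nu\le(\rho\lambda_{h'})^{r-1}$.
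\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sub}]
By (T1) we can fix $p>1$ with $\lambda:=p\lambda_{h/\sqrt p}<1$. Take $\ell,\delta_0$ from Lemma~\ref{l:paths}. Put $q=p(\rho\lambda)^{r-1}$, where $r\ge2$ is so large that
\begin{equation}\label{choice}
4rd^{\ell+3}(d-1)^{r-1}q\le e^{-2}.
\end{equation}
Set $R=r+\ell$, $c'=\min\{\delta_0/r,\,1/(rd^{\ell+r+2})\}$ and $m=\lfloor c'k\rfloor$, and define $\delta>0$ by $q^{-\delta}=e^{c'}$. We may assume that $m\ge1$ and $k\le N$.

Suppose $|\C_x|=k$. We construct $m$ $r$-paths in $\C_x$ at mutual distance larger than $\ell$. The first starts at $x$, and exists because $k>|B(x,r)|$. Let $U$ be the union of the first $i<m$ paths. Since $|B(U,\ell+r)|<k$, some self-avoiding path in $\C_x$ leads from $U$ to the complement of $B(U,\ell+r)$. The $r$ vertices following its last visit to $B(U,\ell)$ form the next path. This path starts at distance $\ell+1$ from an earlier one, which we call its parent.

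There are at most $4^m$ plane trees with $m$ nodes. Given its parent, a path has at most $rd^{\ell+2}$ starting points, and at most $d(d-1)^{r-1}$ continuations from each. So the number of possible families is at most $(4rd^{\ell+3}(d-1)^{r-1})^m$. If $\cyc_R(\C_x)\le\delta k$, at least $m-\delta k$ paths of the family start at $R$-treelike vertices. By Lemma~\ref{l:paths}, such a family lies in $E^{\ge h}$ with probability at most $q^{m-\delta k}$. By \eqref{choice}, the probability in \eqref{tail} is thus at most $e^{-2m}q^{-\delta k}\le e^{2-c'k}$.

The remaining claims follow from Lemma~\ref{l:cycles}, a union bound, and Lemma~\ref{l:lower}.
\end{proof}

\section{Giant and logarithmic components in the supercritical phase}\label{s:super}

We turn to \eqref{R2}.

\begin{theorem}\label{t:super}
\textup{(i)} Let $h<h_\star$. There are $R,\delta,c,C>0$ such that \eqref{tail} holds on every $\beta$-expander, for all $x$ and $1\le k\le\delta N$.

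\textup{(ii)} Assume \eqref{A1} and \eqref{A3}. For every $h\in\mathbb R$, one has $|\C^h_{\max}|/N_n\to\eta(h)$ and $|\C^h_{\sec}|/N_n\to0$ in probability.

\textup{(iii)} Assume \eqref{A1} and \eqref{A2}, and let $h<h_\star$. There are $c,C>0$ such that
\[\lim_{n\to\infty}\PP\big[c\ln N_n\le|\C^h_{\sec}|\le C\ln N_n\big]=1.\]
\end{theorem}

For $y\in\omega\subseteq\G$, let $B_\omega(y,r)$ be the ball in the subgraph induced by $\omega$. A vertex $y\in E^{\ge h}$ is \emph{$(M,r)$-rich} if $|B_{E^{\ge h}}(y,r)|\ge Mr$. Proposition~\ref{p:repel} shows that a component is unlikely to have many rich vertices just outside it. Proposition~\ref{p:grow} shows that any set which is not too large has many rich vertices nearby, with conditional probability bounded below. The order of the quantifiers is what allows us to combine them.

\subsection{Components repel rich vertices}

\begin{proposition}\label{p:repel}
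Let $h\in\mathbb R$, $\ell\ge1$ and $a\in(0,1]$. There is $M\ge1$ such that for every $r\ge\ell$ there are $c,C>0$ with the following property. On every $\beta$-expander and for all $x$ and $k\ge1$,
\[\PP\big[|\C_x|=k,\ B(\C_x,\ell)\setminus\C_x\text{ contains at least $ak$ $(M,r)$-rich vertices}\big]\le Ce^{-ck}.\]
\end{proposition}

The proof rests on a deterministic count. Fix $x\in\omega\subseteq\G$, integers $k,t,r\ge1$, and $M\ge1$. Call $T\subseteq\omega\setminus\{x\}$ \emph{admissible} if
\begin{itemize}
\item $|T|=t$, and the vertices of $T$ are at mutual distance larger than $4r$ in $\G$;
\item the component $S$ of $x$ in $\omega\setminus T$ has $k$ vertices, and $T\subseteq\partial S$;
\item $|B_{\omega\setminus S}(v,2r)|\ge Mr$ for every $v\in T$.
\end{itemize}

\begin{lemma}\label{l:count}
There are at most $(3k/M+td^{2r+1})^t/t!$ admissible sets.
\end{lemma}
\begin{proof}
Given an admissible $T$, we run a breadth-first search that stops at $T$. That is, $\mathcal L_0=\{x\}$, and $\mathcal L_{j+1}$ consists of the neighbours of $\mathcal L_j\setminus T$ in $\omega$ that lie in no earlier layer. The layers partition $S\cup T$. Put $\omega_j=\omega\setminus\bigcup_{i<j}\mathcal L_i$.

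Say that $v\in\mathcal L_j$ \emph{owns} $z$ if the distance from $v$ to $z$ in $\omega_j$ is at most $2r$ and is strictly smaller than the distance in $\omega_j$ from any other vertex of $\mathcal L_j$ to $z$. Call $v$ a \emph{candidate} if it owns at least $Mr$ vertices. The layer $\mathcal L_j$ and its candidates are determined by $\omega$ and $T\cap\bigcup_{i<j}\mathcal L_i$.

Every $v\in T$ is a candidate. Indeed, let $v\in\mathcal L_j$ and $z\in B_{\omega\setminus S}(v,2r)$. A shortest path from $v$ to $z$ in $\omega\setminus S$ meets no other vertex of $T$, so it lies in $\omega_j$. A path of length at most $2r$ in $\omega_j$ from another vertex of $\mathcal L_j$ to $z$ stays within distance $4r$ of $v$. It therefore starts in $S$, and it can leave $S$ only through $v$. So $v$ owns $z$.

Next, suppose that $v\in\mathcal L_j$ is at distance larger than $2r$ from $T$. The vertices it owns lie in $S\cap(\mathcal L_j\cup\dots\cup\mathcal L_{j+2r})$. Each vertex has at most one owner in each layer. Hence there are at most $(2r+1)k/(Mr)\le3k/M$ such candidates. Altogether there are at most $n_0=\lfloor3k/M+td^{2r+1}\rfloor$ candidates.

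List the candidates layer by layer, in a fixed order within each layer, and record for each whether it belongs to $T$. Padded with zeros, this gives a binary word of length $n_0$ with $t$ ones. From this word $T$ can be recovered layer by layer. So there are at most $\binom{n_0}t$ admissible sets.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:repel}]
Until the last paragraph, constants may depend on $\ell$ and $a$ but not on $M$ or $r$. Put $t=\lfloor ak/(4Md^{6r+1})\rfloor$; we may assume $t\ge1$. Let $\mathcal A$ be the event in the proposition, intersected with
\begin{equation}\label{l2b}
\sum_{y\in B(\C_x,\ell+1)}\Psi(y)^2\le c_1(\ell+1)k.
\end{equation}
By \eqref{l2} it suffices to show that $\PP[\mathcal A]\le e^{-t}$.

For each set $S$ and each $y\in B(S,\ell)\setminus S$, fix a shortest path from $S$ to $y$, and let $\gamma_y$ be this path without its first vertex. Thus $\gamma_y$ has at most $\ell$ vertices, and only its first vertex is in $\partial S$. Define $H$ by $H^2=2d^{\ell+1}c_1(\ell+1)/a$.

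Let $S\ni x$ be connected with $|S|=k$. Let $Y\subseteq B(S,\ell)\setminus S$ consist of $t$ vertices at mutual distance larger than $6r$. Write $U=\bigcup_{y\in Y}\gamma_y$ and $T=U\cap\partial S$. Let $\mathcal A(S,Y)$ be the set of fields in $\mathcal A$ for which $\C_x=S$, every $y\in Y$ is rich, and $|\Psi|\le H$ on $B(U,1)$.

On $\mathcal A$, at most $ak/(2d^{\ell+1})$ vertices of $B(\C_x,\ell+1)$ have $|\Psi|>H$. Since $B(\gamma_y,1)\subseteq B(y,\ell)$, at least $ak/2$ of the rich vertices $y$ satisfy $|\Psi|\le H$ on $B(\gamma_y,1)$. We choose the elements of $Y$ among them one by one. As $td^{6r+1}\le ak/4$, this gives
\begin{equation}\label{many}
\sum_{S,Y}\PP[\mathcal A(S,Y)]\ge\frac{(ak/4)^t}{t!}\,\PP[\mathcal A].
\end{equation}

Suppose $\mathcal A(S,Y)$ is non-empty. Then $|\partial S|\ge ak/d^\ell$, and so $|\partial S\setminus T|\ge ak/(2d^\ell)$. We raise the field on $U$, and keep the average zero by lowering it on the rest of $\partial S$. That is, we add $f=f_1-f_2$, where
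\[f_1=(H+|h|)\one_U,\qquad f_2=(H+|h|)\frac{|U|}{|\partial S\setminus T|}\one_{\partial S\setminus T}.\]
We have $\|f_1\|_2^2\le Ct$ and $\|f_2\|_2^2\le Ct^2/k\le Ct$. Let $\psi\in\mathcal A(S,Y)$. The bound on $B(U,1)$ gives $|\langle f_1,\Delta\psi\rangle|\le Ct$. Since $\Delta f_2$ is supported in $B(S,2)$, \eqref{l2b} gives $|\langle f_2,\Delta\psi\rangle|\le C\|f_2\|_2\sqrt k\le Ct$. Comparing the densities at $\psi$ and $\psi+f$, we find
\begin{equation}\label{shift}
\PP[\mathcal A(S,Y)]\le e^{c_2t}\,\PP[\mathcal A(S,Y)+f],
\end{equation}
where $c_2$ does not depend on $M$ or $r$.

The level set $\omega$ of $\psi+f$ is the union of $U$ and the level set of $\psi$. The set $T$ is admissible for $\omega$, with associated component $S$. Indeed, its vertices are more than $6r-2\ell\ge4r$ apart, and each is joined in $\omega\setminus S$ to a rich vertex in fewer than $\ell\le r$ steps. Given $\omega$ and $T$, the set $S$ is determined, and there are at most $d^{(\ell+1)t}$ choices of $Y$. Since $td^{2r+1}\le k/M$, Lemma~\ref{l:count} shows that any field lies in at most $(4d^{\ell+1}k/M)^t/t!$ of the sets $\mathcal A(S,Y)+f$. With \eqref{many} and \eqref{shift} this yields
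\[\PP[\mathcal A]\le\Big(\frac{16e^{c_2}d^{\ell+1}}{aM}\Big)^t.\]
It remains to take $M$ large.
\end{proof}

\subsection{Rich vertices near a given set}

\begin{proposition}\label{p:grow}
Let $h<h_\star$. There are $\ell\ge1$ and $c_3>0$ such that for every $M\ge1$ there are $r\ge\ell$, $R$ and $\delta>0$ with the following property. Let $S$ be a subset of a $\beta$-expander with $1\le|S|=k\le\delta N$ and $\cyc_R(B(S,\ell))\le k$, and put $\bar S=B(S,1)$. Then, on the event $\{\sum_{\bar S}\Psi(y)^2\le c_1(1)k\}$,
\[\PP\big[B(S,\ell)\setminus S\text{ contains at least $k$ $(M,r)$-rich vertices}\ \big|\ \Psi|_{\bar S}\big]\ge c_3.\]
\end{proposition}
\begin{proof}
Fix $\varepsilon>0$ with $h+2\varepsilon<h_\star$, and put $\eta_0=\eta(h+2\varepsilon)>0$. Constants will not depend on $\ell$, $M$ or $r$. We take $\delta$ so small that $d^{\ell+1}\delta\le\frac12$.

We first compare the conditioned field with an unconditioned one. Let $u=\EE[\Psi\mid\Psi|_{\bar S}]$, and let $\tilde u$ be a copy of $u$ independent of $\Psi$. Put $\tilde\Psi=\Psi-u+\tilde u$. Then $\tilde\Psi$ has the law of $\Psi$, and the pair $(\tilde\Psi,\tilde u)$ is independent of $\Psi|_{\bar S}$. From now on we condition on $\Psi|_{\bar S}$.

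By \eqref{green}, $G|_{\bar S}\ge I/4$ and $G^2\le G/\beta$. We have $u=Gf$, where $f=(G|_{\bar S})^{-1}\Psi|_{\bar S}$ is extended by zero. Hence
\[\|u\|_2^2\le\beta^{-1}\langle f,Gf\rangle\le4\beta^{-1}\sum_{y\in\bar S}\Psi(y)^2\le Ck.\]
The covariance of $\tilde u$ is at most $I/\beta$ and has rank at most $|\bar S|$. So $s(w)=\EE[\tilde u(w)^2]$ satisfies $s\le C$ and $\sum_ws(w)\le Ck$. Define
\[D_0=\bar S\cup\{|u|>\varepsilon\},\qquad D=D_0\cup\{|\tilde u|>\varepsilon\},\qquad\phi=\one_{D_0}+s.\]
Then $\|\phi\|_\infty\le C$ and $\|\phi\|_1\le Ck$. Outside $D$, the inequality $\tilde\Psi\ge h+2\varepsilon$ implies $\Psi\ge h$.

Let $A$ be the set of $R$-treelike vertices of $B(S,\ell)$. By \eqref{expand},
\begin{equation}\label{Abig}
|A|\ge\big((1+\beta/2)^\ell-1\big)k.
\end{equation}
For $y\in A$, let $\mathcal P_y$ be the set of geodesics of length $r$ starting at $y$ on which $\tilde\Psi\ge h+2\varepsilon$. If $|\mathcal P_y|\ge2Mr$, let $\xi_{y,w}$ be the proportion of these geodesics that contain $w$. Otherwise let $\xi_{y,w}=0$. Put $q_j=1/|S(\rot,j)|$. We choose $r\ge\ell$ large, using \eqref{growth}, and then $R\ge r$ large, using Lemma~\ref{l:local} and the symmetry of the tree, so that
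\[\PP[|\mathcal P_y|\ge2Mr]\ge\eta_0/2,\qquad\EE\xi_{y,w}\le2q_j\quad\text{for }w\in S(y,j),\ j\le r.\]
If $|\mathcal P_y|\ge2Mr$ and $\sum_{w\in D}\xi_{y,w}\le\frac12$, then at least $Mr$ geodesics in $\mathcal P_y$ avoid $D$. In that case $y\notin S$ and $y$ is rich. The number $Z$ of rich vertices in $A\setminus S$ therefore satisfies
\begin{equation}\label{EZ}
\EE Z\ge\frac{\eta_0}2|A|-2\sum_{y\in A}\sum_w\EE[\xi_{y,w};\,w\in D].
\end{equation}

For $w\in S(y,j)$ we have
\[\EE\big[\xi_{y,w};\,|\tilde u(w)|>\varepsilon\big]\le2\min\{q_j,\,e^{-\varepsilon^2/(2s(w))}\}\le C(j+1)q_js(w).\]
The last inequality is clear if $s(w)\ge\varepsilon^2/(4(j+1)\ln d)$. Otherwise it follows from $e^{-\varepsilon^2/(2s(w))}\le d^{-(j+1)}\cdot4s(w)/\varepsilon^2$. Thus $\EE[\xi_{y,w};w\in D]\le C(j+1)q_j\phi(w)$.

Now $q_j<\sigma^2\rho^j$, which is the Green function of the tree at distance $j$. Also $Q^i$ dominates $Q^i_\T$ under the covering map, and $Q_\T^i$ vanishes at distance $j>i$. Hence there is $i_0=i_0(r)\ge1$ such that $(j+1)q_j\le\sum_{i\le i_0}(i+1)Q^i(y,w)$ for all $j\le r$ and $w\in S(y,j)$. By \eqref{green}, the subtracted term in \eqref{EZ} is at most
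\[C\sum_{i\le i_0}(i+1)\langle\one_A,Q^i\phi\rangle\le C\sqrt{|A|k}+Ci_0^2\delta|A|.\]
By \eqref{Abig} we can fix $\ell$, independently of $M$, so that $C\sqrt{|A|k}\le\eta_0|A|/8$ and $k\le\eta_0|A|/8$. We choose $\delta$ last, with $Ci_0^2\delta\le\eta_0/8$. Then $\EE Z\ge\eta_0|A|/4$. Since $Z\le|A|$, it follows that $\PP[Z\ge k]\ge\eta_0/8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:super}]
(i) Take $\ell$ from Proposition~\ref{p:grow}. Then take $M$ from Proposition~\ref{p:repel} with $a=1$, and then $r,R,\delta$ from Proposition~\ref{p:grow}. The event $\{\C_x=S\}$ depends only on $\Psi|_{B(S,1)}$. Summing over $S$ and using \eqref{l2}, we obtain for $k\le\delta N$
\[\PP\big[|\C_x|=k,\ \cyc_R(B(\C_x,\ell))\le k\big]\le e^{-k}+c_3^{-1}Ce^{-ck}.\]
Since $\cyc_R(B(S,\ell))\le d^{\ell+1}\cyc_{R+\ell}(S)$, claim (i) follows with $R+\ell$ in place of $R$ and a smaller $\delta$.

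(ii) Write $N=N_n$. By Lemma~\ref{l:local}, \eqref{A3} and a second moment computation, the proportion of $x$ with $|\C_x|\ge m$ converges in probability to $\PP[|\C_\rot^h|\ge m]$. This limit decreases to $\eta(h)$ as $m\to\infty$. In view of (T4), this settles the case $h\ge h_\star$.

Let $h<h_\star$, and take $R,\delta$ from (i). Call a component \emph{large} if it has more than $\delta N$ vertices. The components $S$ with $\cyc_R(S)>\delta|S|$ have total size at most $\cyc_R(\G_n)/\delta=o(N)$. So by (i), the expected number of $x$ with $m\le|\C_x|\le\delta N$ is at most $Ce^{-cm}N+o(N)$. It follows that the large components have total size $(\eta(h)+o(1))N$, and that all others have size $o(N)$, in probability. It remains to rule out two large components.

By \eqref{expand} there is $\ell'$ such that any two sets of size at least $\delta N/4$ are within distance $\ell'$ of each other. Take $M$ from Proposition~\ref{p:repel} for $\ell'$ and $a=\delta/2$. Let $\varepsilon>0$. By \eqref{growth} we can choose $r\ge\ell'$, and then $m$, such that
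\[\PP\big[|\C_\rot^h|\ge m,\ \rot\text{ is not $(M,r)$-rich}\big]<\varepsilon\delta/4.\]
By Lemma~\ref{l:local} and Markov's inequality, for large $n$ the following has probability at least $1-\varepsilon$: at most $\delta N/4$ vertices of large components fail to be rich. On this event, let $S\ne S'$ be large components. Fewer than $\delta N/4$ vertices lie outside $B(S,\ell')$. So $S'\cap B(S,\ell')$ contains at least $\delta N/2\ge a|S|$ rich vertices. By Proposition~\ref{p:repel} and a union bound over $x$ and $k$, this has probability at most $CN^2e^{-c\delta N}$. As $\varepsilon$ was arbitrary, (ii) follows.

(iii) By (i), Lemma~\ref{l:cycles} and a union bound, with high probability no component has size between $C\ln N_n$ and $\delta N_n$. Together with (ii) this gives the upper bound. The lower bound follows from Lemma~\ref{l:lower} and (ii).
\end{proof}

\section{Mesoscopic components in the critical window}\label{s:crit}

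In this section $dN$ is even, and $\G$ is uniform among the connected simple $d$-regular graphs on $N$ labelled vertices. (A uniform simple $d$-regular graph is connected with high probability.) The symbol $\PP$ now denotes the joint law of $\G$ and $\Psi$. With $\chi$ as in (T1), put $m_j=\int\chi^j\,d\nu$ and
\[\mathfrak a=m_1\Big(\frac{d^2}{(d-1)(d-2)m_3}\Big)^{1/3},\qquad\mathfrak b=\frac{(d-1)\,\mathfrak a^2\,\chi(h_\star)^2\,\nu(h_\star)}{d\,m_1^2}.\]
For $\lambda\in\mathbb R$, consider the excursions of $B(u)+\lambda u-u^2/2$, $u\ge0$, above its running minimum. By \cite{Al}, almost surely their lengths can be arranged as a sequence $\zeta_1(\lambda)\ge\zeta_2(\lambda)\ge\dots>0$ tending to zero.

\begin{theorem}\label{t:crit}
Let $\theta\in\mathbb R$ and $h_N=h_\star-\theta N^{-1/3}$. Let $\C_{(1)},\C_{(2)},\dots$ be the components of $E^{\ge h_N}$ in decreasing order of size. For every $j\ge1$, as $N\to\infty$,
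\[N^{-2/3}\big(|\C_{(1)}|,\dots,|\C_{(j)}|\big)\longrightarrow\mathfrak a\,\big(\zeta_1(\mathfrak b\theta),\dots,\zeta_j(\mathfrak b\theta)\big)\qquad\text{in law.}\]
\end{theorem}

We first show that the values of $\Psi$ along the edges are distributed as on the tree, up to an error $N^{-1/2+o(1)}$. A switching identity then expresses the law of an exploration step through the values on the unexplored edges. The only significant correction to the kernel $K$ comes from the edges already explored, and it produces the parabolic drift.

We write $X_N=O_\PP(x_N)$ if $X_N/x_N$ is tight, and $X_N=o_\PP(x_N)$ if this ratio tends to zero in probability. Constants may depend on $\theta$ and on the parameters $A$ and $T$ introduced below.

\subsection{The empirical law of the field on edges}

We attach $d$ half-edges to each vertex and represent $\G$ by a pairing $\mathfrak m$, uniform among those giving a simple connected graph. For a half-edge $g$, let $g'$ be its partner and $\Psi(g)$ the value of the field at its vertex. On such pairings, the joint density of $(\mathfrak m,\Psi)$ is proportional to
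\begin{equation}\label{density}
\big(\det\Delta(\mathfrak m)\big)^{1/2}\exp\Big(-\frac12\sum_x\psi(x)^2+\frac1d\sum_{\{x,y\}\text{ edge}}\psi(x)\psi(y)\Big).
\end{equation}
Determinants are taken on the hyperplane of functions with sum zero.

Huang and Yau \cite{HY} proved that, for every $\varepsilon>0$ and large $N$, with probability at least $1-N^{-1+\varepsilon}$ all non-trivial adjacency eigenvalues are at most $2\sqrt{d-1}+o(1)$ in absolute value. We can thus fix $\beta=\beta(d)>0$ such that the event $\mathcal H$ that $\G$ is a $\beta$-expander satisfies $\PP[\mathcal H^c]\le N^{-1/2}$ for large $N$. On $\mathcal H$ define
\[\dev(x)=\sum_{y\sim x}\big(|G(x,x)-\sigma^2|+|G(y,y)-\sigma^2|+|G(x,y)-\rho\sigma^2|\big).\]
Put $\dev(x)=0$ on $\mathcal H^c$, and let $\mathcal E=1+\sum_x\dev(x)$. For a function $f$ on $\mathbb R^2$ let
\[\pi(f)=\frac1{dN}\sum_gf(\Psi(g),\Psi(g')),\qquad\pi_\infty(f)=\iint f(v,v')\,\nu(v')K(v',v)\,dv\,dv'.\]
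Large values of the field are controlled by $V(a)=\exp(6a^2/(25\sigma^2))$. For $A\ge1$ put
\[\Omega_A=\Big\{\sum_xV(\Psi(x))^2\le AN,\quad|E^{\ge h_\star+1}|\ge N/A\Big\}.\]

\begin{lemma}\label{l:static}
\textup{(i)} $\EE\mathcal E\le C(\ln N)^3$.

\textup{(ii)} If $f$ is measurable and $|f(v,v')|\le V(v)$, then
\[\EE\Big[|\pi(f)-\pi_\infty(f)|;\ \sum_xV(\Psi(x))^2\le AN\Big]\le C(\ln N)^3N^{-1/2}.\]

\textup{(iii)} $\lim_{A\to\infty}\liminf_{N\to\infty}\PP[\Omega_A]=1$.
\end{lemma}
\begin{proof}
(i) Let $y\in B(x,1)$. Lifting the walk to the tree shows that $Q^j(x,y)$ exceeds the corresponding entry of $Q_\T^j$ by a non-negative amount. This amount is at most the probability that the edges at $x$, together with those crossed by the lazy walk in $j$ steps, contain a cycle.

In a uniform pairing we reveal these at most $j+d$ edges one at a time, as in \cite{BS}. For $j\le C\ln N$, each of them closes a cycle with probability at most $C(j+1)/N$. A uniform pairing is simple and connected with probability bounded below \cite{Wo}. So the averaged excess is at most $C(j+1)^2/N$. On $\mathcal H$ the terms with $j>C\ln N$ contribute at most $1/N$ to $G$ and to $g_\T$, by \eqref{green}. Summing over $j$ and $x$ proves (i).

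(ii) The event $\mathcal H^c$ contributes at most $CN^{-1/2}$. We condition on a graph in $\mathcal H$. Call $x$ \emph{exceptional} if $\dev(x)>\varepsilon_0$, where $\varepsilon_0$ is a small constant. There are at most $C\mathcal E$ such vertices. On the event in (ii), they contribute at most $C\mathcal EN^{-1/2}$ to $\pi(f)-\pi_\infty(f)$.

Let $g$ be a half-edge at a non-exceptional vertex $x$, and put $f_g=f(\Psi(g),\Psi(g'))$. The vector $(\Psi(g),\Psi(g'))$ is uniformly non-degenerate. Since $12/25<1/2$, we have $\EE f_g^2\le C$ for small $\varepsilon_0$. Differentiating the Gaussian density in the covariance gives $|\EE f_g-\pi_\infty(f)|\le C\dev(x)$.

It remains to bound the variance of $\sum_gf_g$ by $CN$. Split $f_g$ into its orthogonal projection on affine functions of $(\Psi(g),\Psi(g'))$ and a remainder. The linear coefficients are bounded, so the sum of the projections has variance at most $CN$, because $G\le I/\beta$. Next take two half-edges, and expand their remainders in Hermite polynomials of the canonical coordinates of the two Gaussian vectors. Only degrees at least two occur. So the covariance of the remainders is at most $C$ times the square of the largest canonical correlation. This is at most $C\max G(x,y)^2$, the maximum being over the endpoints $x$ of one edge and $y$ of the other. The sum over all pairs is at most $C\operatorname{tr}G^2\le CN$.

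(iii) Given a graph in $\mathcal H$, we have $\EE V(\Psi(x))^2\le C$ at non-exceptional vertices, with $C$ independent of $A$. With high probability there are at most $(\ln N)^4$ exceptional vertices. Their variances are at most $1/\beta$, so with high probability $|\Psi|\le(\ln N)^{1/3}$ on all of them. Markov's inequality now handles the first condition in $\Omega_A$. The second follows from (ii) with $f=\one_{\{v\ge h_\star+1\}}$.
\end{proof}

By (iii) it suffices to prove Theorem~\ref{t:crit} conditionally on $\Omega_A$, for each large $A$. \emph{From now on $\PP$ is conditioned on $\Omega_A$.} This event depends on $\Psi$ alone. On it, $V(\Psi(x))\le C\sqrt N$ and $|\Psi(x)|\le C\sqrt{\ln N}$ for all $x$.

\subsection{The law of an exploration step}

Call $x$ \emph{open} if $\Psi(x)\ge h_N$. We reveal $\Psi$ and put the open vertices in a uniformly random order. Initially no vertex is discovered and no half-edge is active. Step $t=1,2,\dots$ of the exploration goes as follows.
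\begin{enumerate}
\item If no half-edge is active, discover the first undiscovered open vertex, call it a \emph{root}, and activate its $d$ half-edges.
\item Let $e_t$ be the oldest active half-edge, with ties broken by a fixed rule. Reveal its partner $e_t'$ and deactivate $e_t$.
\item If $e_t'$ is active, deactivate it and call $t$ a \emph{surplus step}. If $e_t'$ belongs to an undiscovered open vertex, discover that vertex and activate its other $d-1$ half-edges.
\end{enumerate}
This explores the components of $E^{\ge h_N}$ one after another. Let $x_t$ be the vertex of $e_t$, and put $a_t=\Psi(e_t)$ and $b_t=\Psi(e_t')$. Let $\F_t$ be generated by $\Psi$, the order, and the edges revealed before step $t$. Then $e_t$ and $a_t$ are $\F_t$-measurable. We fix $T>0$ and consider the steps $t\le t_*=\lfloor TN^{2/3}\rfloor$. For large $N$ all of them take place.

Fix a smooth probability density $w$ supported in $[-1,1]$, and define
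\[\kappa(a;v,v')=\frac{w(v'-\rho a)\,K(a,v)}{\nu(v')\,K(v',v)}.\]
Under the probability measure $\kappa(a;\cdot)\pi_\infty$, the variables $v$ and $v'$ are independent, and $v$ has density $K(a,\cdot)$. In particular
\begin{equation}\label{kmean}
\pi_\infty\big(F(v)\kappa(a;v,v')\big)=KF(a).
\end{equation}
For $|v'-\rho a|\le1$, a direct computation gives
\[\ln\frac{K(a,v)}{\nu(v')K(v',v)}=\frac{av}{d\sigma^2}+O(1+|a|+|v|).\]
Since $d\ge3$ and $4\cdot\frac{18}{125}\cdot\frac{27}{125}>\frac19$, it follows that
\begin{equation}\label{kbound}
e^{|a|}(1+v^2)\big(\kappa+|\partial_a\kappa|\big)(a;v,v')\le CV(a)^{3/5}V(v)^{9/10}.
\end{equation}

Let $g$ be a half-edge not revealed in steps $1,\dots,t$. Let $\mathfrak m^g$ be the pairing obtained by replacing $\{e_t,e_t'\}$ and $\{g,g'\}$ with $\{e_t,g\}$ and $\{e_t',g'\}$. If $\mathfrak m^g$ is simple, put
\[p_t(g)=\min\Big\{1,\Big(\frac{\det\Delta(\mathfrak m^g)}{\det\Delta(\mathfrak m)}\Big)^{1/2}\Big\},\]
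which vanishes if $\mathfrak m^g$ is disconnected. In all other cases, including those where $g$ is revealed by step $t$, put $p_t(g)=0$. For a function $F$ on half-edges define
\[\Lambda_t(F)=\frac1{dN}\sum_gF(g)\,\kappa(a_t;\Psi(g),\Psi(g'))\,p_t(g).\]
A function on $\mathbb R$ is regarded as a function on half-edges through $\Psi$.

\begin{lemma}\label{l:switch}
For every $\F_t$-measurable function $F$ on half-edges,
\[\EE[F(e_t')\Lambda_t(1)\mid\F_t]=\EE[\Lambda_t(F)\mid\F_t].\]
\end{lemma}
\begin{proof}
Fix the field, the order and the edges revealed before step $t$, and write $a=a_t$. The map $(\mathfrak m,g)\mapsto(\mathfrak m^g,e_t')$ is an involution on the pairs that are compatible with these data and for which $\mathfrak m^g$ is defined, simple and connected. It exchanges the roles of $e_t'$ and $g$.

Let $b,v,v'$ be the values of the field at $e_t',g,g'$. The involution exchanges $b$ and $v$, and fixes $v'$. By \eqref{density}, the conditional probability of $\mathfrak m$ times $\kappa(a;v,v')p_t(g)$ equals
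\[\min\{\det\Delta(\mathfrak m),\det\Delta(\mathfrak m^g)\}^{1/2}\cdot e^{(ab+vv')/d}\kappa(a;v,v')\]
times a factor unchanged by the switching. Now $K(a,v)$ is the product of $e^{av/d}$, a function of $a$, and a function of $v$. Hence $e^{(ab+vv')/d}\kappa(a;v,v')$ is $e^{a(b+v)/d}$ times a function of $(a,v')$. The whole expression is thus invariant under the involution. Summing it against $F(e_t')$ or against $F(g)$ gives the same result.
\end{proof}

A \emph{test function} is a deterministic measurable $F:\mathbb R\to\mathbb R$, possibly depending on $N$, with $|F(v)|\le C(1+v^2)$ uniformly in $N$. For such $F$ we write
\begin{equation}\label{decomp}
\Lambda_t(F)=KF(a_t)-D_t(F)+\err_t(F),
\end{equation}
where the $\F_t$-measurable term
\[D_t(F)=\frac1{dN}\sum_{s<t}\big(F(a_s)\kappa(a_t;a_s,b_s)+F(b_s)\kappa(a_t;b_s,a_s)\big)\]
accounts for the explored edges. Put $W_t=\sum_{s\le t}(V(a_s)+V(b_s))$. By \eqref{kbound},
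\begin{equation}\label{Dbound}
|D_t(F)|\le CN^{-1}V(a_t)^{3/5}W_{t-1}\le CN^{-7/10}W_{t-1}.
\end{equation}

\begin{lemma}\label{l:err}
For every test function $F$ there is a random variable $\xi_F\ge0$ with $\EE\xi_F\le C(\ln N)^3N^{-1/2}$ such that, for all $t\le t_*$,
\[|\err_t(F)|\le V(a_t)^{3/5}\big(\xi_F+C\dev(x_t)\big).\]
\end{lemma}
\begin{proof}
By \eqref{kmean} and \eqref{kbound},
\begin{equation}\label{twoterms}
|\err_t(F)|\le\big|(\pi-\pi_\infty)(F\kappa(a_t;\cdot))\big|+\frac{CV(a_t)^{3/5}}N\sum_gV(\Psi(g))(1-p_t(g)),
\end{equation}
where the sum is over the half-edges not revealed before step $t$. As $V$ increases with $|a|$, the first term divided by $V(a_t)^{3/5}$ is at most
\[\big|(\pi-\pi_\infty)(F\kappa(0;\cdot))\big|+\int_{\mathbb R}V(a)^{-3/5}\big|(\pi-\pi_\infty)(F\partial_a\kappa(a;\cdot))\big|\,da.\]
This does not depend on $t$. Its expectation is at most $C(\ln N)^3N^{-1/2}$, by \eqref{kbound} and Lemma~\ref{l:static}(ii).

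For the second term, assume that $\mathcal H$ holds. Let $x,y,z,z'$ be the vertices of $e_t,e_t',g,g'$. If $\dist(x,z)>3$, then $\mathfrak m^g$ is simple and
\[\Delta(\mathfrak m^g)=\Delta(\mathfrak m)+\tfrac1d(\phi_1\phi_2^{\mathsf T}+\phi_2\phi_1^{\mathsf T}),\qquad\phi_1=\one_x-\one_{z'},\quad\phi_2=\one_y-\one_z.\]
Consequently
\[\frac{\det\Delta(\mathfrak m^g)}{\det\Delta(\mathfrak m)}=\Big(1+\frac{\langle\phi_1,G\phi_2\rangle}d\Big)^2-\frac{\langle\phi_1,G\phi_1\rangle\langle\phi_2,G\phi_2\rangle}{d^2}.\]
Replace $G$ by its tree values on each of the edges $\{x,y\}$ and $\{z,z'\}$, and by zero between them. The right-hand side becomes $(1+2\rho\sigma^2/d)^2-4\sigma^4/d^2$, which equals $1$. The entries of $G$ are bounded, and so
\[1-p_t(g)\le C\Big(\dev(x)+\dev(z)+\sum_{i\in\{x,y\},\,j\in\{z,z'\}}|G(i,j)|\Big)+\one_{\{\dist(x,z)\le3\}}.\]
Multiply by $V(\Psi(g))/N$ and sum over $g$. On $\Omega_A$ the four terms contribute at most $C\dev(x)$, $C\mathcal EN^{-1/2}$, $CN^{-1/2}$ and $CN^{-1/2}$. For the third we use the Cauchy--Schwarz inequality and $\sum_jG(i,j)^2\le\beta^{-2}$.

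On $\mathcal H^c$ the second term of \eqref{twoterms} is at most $CV(a_t)^{3/5}$. The lemma follows from Lemma~\ref{l:static}(i) and $\PP[\mathcal H^c]\le CN^{-1/2}$.
\end{proof}

We next show that the exploration does not concentrate on large values of the field. Call step $t$ \emph{regular} if $\Lambda_t(1)\ge\frac12$. By Lemma~\ref{l:switch}, \eqref{kbound} and $p_t\le1$, every $\F_t$-measurable $F\ge0$ satisfies
\begin{equation}\label{crude}
\EE[F(e_t');\,t\text{ regular}\mid\F_t]\le\frac{CV(a_t)^{3/5}}N\sum_gF(g)V(\Psi(g))^{9/10}.
\end{equation}

\begin{lemma}\label{l:apriori}
One has $W_{t_*}=O_\PP(N^{2/3})$. The number of irregular steps $t\le t_*$ is $O_\PP(N^{0.31})$. For every test function $F$, $\sum_{t\le t_*}\EE[|\err_t(F)|\mid\F_t]=O_\PP(N^{0.31})$.
\end{lemma}
\begin{proof}
Fix $H\ge1$, and let $\tau$ be the minimum of $t_*$ and the first $t$ with $W_t>HN^{2/3}$. Then $\{t\le\tau\}\in\F_t$. Below, $N$ is large depending on $H$, and constants do not depend on $H$. We have $W_\tau\le2HN^{2/3}$. By \eqref{Dbound}, $D_t(1)\le\frac14$ for $t\le\tau$.

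Each vertex occurs at most $d$ times as $x_t$. So Lemma~\ref{l:err} gives
\begin{equation}\label{errsum}
\EE\sum_{t\le\tau}|\err_t(F)|\le2HN^{2/3}\,\EE\xi_F+CN^{3/10}\,\EE\mathcal E\le N^{0.31}.
\end{equation}
An irregular step $t\le\tau$ has $|\err_t(1)|\ge\frac14$. The expected number of such steps is therefore at most $4N^{0.31}$. By the Cauchy--Schwarz inequality and the definition of $\Omega_A$, they contribute at most $CN^{0.655}$ to $\EE\sum_{t\le\tau}V(b_t)$. For the regular steps, \eqref{crude} with $F=V$ and H\"older's inequality bound the contribution by
\[C\,\EE\sum_{t\le\tau}V(a_t)^{3/5}\le Ct_*^{2/5}(2HN^{2/3})^{3/5}\le CH^{3/5}N^{2/3}.\]

Each $x_t$ is a root or the vertex of an earlier $e_s'$. The roots used up to step $t_*$ are among the first $2t_*$ open vertices in the random order. On $\Omega_A$ the average of $V(\Psi)$ over the open vertices is bounded, so the roots contribute at most $CN^{2/3}$ to $\EE\sum_{t\le\tau}V(a_t)$. Altogether $\EE W_\tau\le CH^{3/5}N^{2/3}$, and hence $\PP[W_{t_*}>HN^{2/3}]\le CH^{-2/5}$. This proves the first claim. It also shows that $\tau=t_*$ with probability close to one for large $H$, so the other claims follow from \eqref{errsum}.
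\end{proof}

We can now identify the law of a step. Put $q_t(F)=\EE[F(b_t)\mid\F_t]-KF(a_t)$.

\begin{proposition}\label{p:step}
For every test function $F$, one has $\sum_{t\le t_*}|q_t(F)|=O_\PP(N^{1/3})$ and
\[\sum_{t\le t_*}\big|q_t(F)+D_t(F)-KF(a_t)D_t(1)\big|=o_\PP(N^{1/3}).\]
\end{proposition}
\begin{proof}
Inserting \eqref{decomp} in Lemma~\ref{l:switch} gives
\[(1-D_t(1))\,q_t(F)=KF(a_t)D_t(1)-D_t(F)+\EE[\err_t(F)-F(b_t)\err_t(1)\mid\F_t].\]
We have $|F(b_t)|\le C\ln N$. By Lemma~\ref{l:apriori}, the absolute values of the last term sum to $o_\PP(N^{1/3})$. By \eqref{Dbound}, those of the other two terms on the right sum to at most $CW_{t_*}^2/N=O_\PP(N^{1/3})$. Finally, $\max_{t\le t_*}D_t(1)=O_\PP(N^{-1/30})$.
\end{proof}

\subsection{The exploration walk and its excursions}

The function $\bar\chi=(d-1)K\chi$ is smooth and positive, and equals $\chi$ on $[h_\star,\infty)$. Put $\chi_N=\bar\chi\one_{[h_N,\infty)}$. By (T2), $c\le\chi_N(a)\le C(1+|a|)$ for $a\ge h_N$, so $\chi_N$ and $\chi_N^2$ are test functions. Uniformly in $a\ge h_N$,
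\begin{equation}\label{linear}
\begin{split}
(d-1)K\chi_N(a)-\chi_N(a)&=(d-1)\int_{h_N}^{h_\star}K(a,v)\bar\chi(v)\,dv\\
&=\theta N^{-1/3}(d-1)\chi(h_\star)K(a,h_\star)+O(N^{-2/3}).
\end{split}
\end{equation}
The exploration walk is
\[X_t=\sum_{s\le t}\big((d-1)\chi_N(b_s)-\chi_N(a_s)\big).\]
Let $Y_t$ be the sum of $\chi_N$ over the half-edges that are active after step $t$, with $Y_0=0$. For $t\ge1$, $Y_t=0$ exactly when step $t$ completes a component. By construction
\begin{equation}\label{Y}
Y_t=X_t+I_t-J_t.
\end{equation}
Here $I_t$ is the sum of $d\chi_N$ over the roots used up to step $t$, and $J_t$ is the sum of $d\chi_N(b_s)$ over the surplus steps $s\le t$.

\begin{lemma}\label{l:active}
Up to step $t_*$, the number of roots and the maximal number of active half-edges are $O_\PP(N^{1/3})$, and the number of surplus steps is $O_\PP(N^{0.31})$. Moreover,
\begin{equation}\label{reflect}
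J_{t_*}=o_\PP(N^{1/3}),\qquad\max_{t\le t_*}\Big|I_t+\min_{s\le t}X_s\Big|=o_\PP(N^{1/3}).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{linear} and Proposition~\ref{p:step}, the conditional means of the increments of $X$ have absolute sum $O_\PP(N^{1/3})$. Their conditional variances sum to at most $C\sum_t(K(\chi_N^2)(a_t)+|q_t(\chi_N^2)|)=O_\PP(N^{2/3})$. Hence $\max_{t\le t_*}|X_t|=O_\PP(N^{1/3})$.

Let $s+1\le t$ be the first step of the component explored at step $t$. Then $Y_s=0$, so
\begin{equation}\label{start}
I_t=I_s+O(\sqrt{\ln N})=-X_s+J_s+O(\sqrt{\ln N}).
\end{equation}
By \eqref{Y}, $Y_t\le X_t-X_s+C\sqrt{\ln N}$. As $\chi_N\ge c$ on open vertices, this bounds the number of active half-edges.

Apply \eqref{crude} to the indicator of the set of active half-edges. By H\"older's inequality on $\Omega_A$, the sum of $V^{9/10}$ over this set is $O_\PP((N^{1/3})^{11/20}N^{9/20})=O_\PP(N^{19/30})$, uniformly in $t$. So the conditional probabilities that a step is both regular and surplus sum to $O_\PP(N^{-1+2/3+19/30})=O_\PP(N^{3/10})$. With Lemma~\ref{l:apriori} this bounds the number of surplus steps, and hence $J_{t_*}$.

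Since $Y\ge0$, we have $I_t\ge I_s\ge-X_s$ for all $s\le t$. Together with \eqref{start}, this proves \eqref{reflect}. Finally, each root adds at least $c$ to $I$, which bounds the number of roots.
\end{proof}

Let $\mu_\star$ be the probability measure $\chi\nu/m_1$.

\begin{lemma}\label{l:lln}
The measures $\mu_N=N^{-2/3}\sum_{t\le t_*}\delta_{(tN^{-2/3},a_t,b_t)}$ on $[0,T]\times\mathbb R^2$ converge weakly, in probability, to $du\,\mu_\star(da)K(a,b)\,db$.
\end{lemma}
\begin{proof}
Fix $u\le T$; all sums are over $t\le uN^{2/3}$. Let $F_1,F_2$ be bounded and possibly dependent on $N$. Proposition~\ref{p:step} and an $L^2$ bound for martingales give
\begin{equation}\label{mg}
\sum_tF_1(a_t)\big(F_2(b_t)-KF_2(a_t)\big)=o_\PP(N^{2/3}).
\end{equation}
It therefore suffices to show that $N^{-2/3}\sum_t\delta_{a_t}\to u\mu_\star$. These random measures are tight by Lemma~\ref{l:apriori}. Let $\mu$ be a subsequential limit in law. Almost surely it has mass $u$ and $\int V\,d\mu<\infty$.

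Every activated half-edge is used as some $e_t$, or is removed at a surplus step, or is still active. So Lemma~\ref{l:active} and \eqref{mg} give, for bounded continuous $F$,
\begin{align*}
\sum_tF(a_t)&=(d-1)\sum_t(F\one_{[h_N,\infty)})(b_t)+O_\PP(N^{1/3})\\
&=(d-1)\sum_tK(F\one_{[h_\star,\infty)})(a_t)+o_\PP(N^{2/3}).
\end{align*}
Hence, almost surely, $\mu$ has density $(d-1)\one_{\{v\ge h_\star\}}\int\mu(da)K(a,v)$. The finite measure $\chi\mu$ is thus invariant for the Markov kernel $(d-1)K(a,v)\chi(v)/\chi(a)$ on $[h_\star,\infty)$. This kernel has a strictly positive density, so it has at most one invariant probability measure. By reversibility of $K$, that measure is $\chi^2\nu$. Therefore $\mu=u\mu_\star$.
\end{proof}

\begin{proposition}\label{p:fclt}
The processes $(N^{-1/3}X_{\lfloor uN^{2/3}\rfloor})_{u\ge0}$ converge in law, locally uniformly, to
\[\mathcal X(u)=\Big(\frac{(d-2)m_3}{m_1}\Big)^{1/2}B(u)+\frac{\theta\chi(h_\star)^2\nu(h_\star)}{m_1}\,u-\frac{(d-2)m_3}{2d(d-1)m_1^2}\,u^2.\]
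\end{proposition}
\begin{proof}
By Lemma~\ref{l:apriori}, $\int(V(a)+V(b))\,d\mu_N=O_\PP(1)$. So the convergence in Lemma~\ref{l:lln} extends to integrands bounded by $C(V(a)+V(b))^{9/10}$, provided they converge locally uniformly off a closed null set of the limit. The same holds for $\mu_N\otimes\mu_N$ with the product bound. This covers all integrands below, by \eqref{kbound}. The resulting limits hold uniformly in $u\le T$, because the positive and negative parts give monotone functions of $u$ with continuous limits.

Using the reversibility of $K$ and $K\chi=\rho\chi$ on $[h_\star,\infty)$, we compute
\[\varsigma:=\int\big(K(\chi^2)-(K\chi)^2\big)\,d\mu_\star=\rho(1-\rho)\frac{m_3}{m_1}.\]
By Proposition~\ref{p:step}, the conditional variances of the increments of $X$, summed up to step $uN^{2/3}$ and divided by $N^{2/3}$, converge in probability to $(d-1)^2\varsigma u=(d-2)m_3u/m_1$. The increments are $O(\sqrt{\ln N})$. The functional central limit theorem for martingales thus gives the Brownian term.

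The conditional mean of the $t$-th increment is $(d-1)q_t(\chi_N)$ plus the expression \eqref{linear} at $a=a_t$. After summation and division by $N^{1/3}$, the latter contributes
\[\theta u(d-1)\chi(h_\star)\int K(a,h_\star)\,\mu_\star(da)=\theta u\,\chi(h_\star)^2\nu(h_\star)/m_1.\]

For the former, put $\Phi_N(a;v,v')=(\chi_N(v)-K\chi_N(a))\kappa(a;v,v')$. By Proposition~\ref{p:step},
\[-N^{-1/3}\!\!\sum_{t\le uN^{2/3}}\!\!q_t(\chi_N)=\frac1{dN^{4/3}}\sum_{s<t\le uN^{2/3}}\big(\Phi_N(a_t;a_s,b_s)+\Phi_N(a_t;b_s,a_s)\big)+o_\PP(1).\]
The sum of the measure $\mu_\star(dv)K(v,v')\,dv'$ and its image under $(v,v')\mapsto(v',v)$ is $m_1^{-1}(\chi(v)+\chi(v'))\pi_\infty$. So the right-hand side converges to
\[\frac{u^2}{2dm_1}\int\mu_\star(da)\ \pi_\infty\Big(\big(\chi(v)+\chi(v')\big)\big(\chi(v)-K\chi(a)\big)\kappa(a;v,v')\Big).\]
Under $\kappa(a;\cdot)\pi_\infty$ the variables $v$ and $v'$ are independent, and $\chi(v)$ has mean $K\chi(a)$. The term with $\chi(v')$ therefore vanishes, and the limit equals $\varsigma u^2/(2dm_1)$. Multiplying by $-(d-1)$ gives the quadratic term of $\mathcal X$.
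\end{proof}

\begin{proof}[Proof of Theorem \ref{t:crit}]
Put $\underline{\mathcal X}(u)=\min_{u'\le u}\mathcal X(u')$. By Proposition~\ref{p:fclt}, \eqref{Y} and \eqref{reflect}, the rescaled pair $(Y,I)$ converges in law to $(\mathcal X-\underline{\mathcal X},-\underline{\mathcal X})$. By Skorokhod's theorem we may assume, for this paragraph, that the convergence is almost sure and locally uniform. Let $\mathcal Z_N=\{tN^{-2/3}:Y_t=0\}$ and $\mathcal Z=\{\mathcal X=\underline{\mathcal X}\}$. Every limit point of $\mathcal Z_N$ lies in $\mathcal Z$. Conversely, almost surely $\underline{\mathcal X}$ is non-constant in every neighbourhood of every point of $\mathcal Z$. This is classical for Brownian motion and carries over by the Cameron--Martin theorem. Since $I$ increases only when a new component is started, every point of $\mathcal Z$ is a limit of points of $\mathcal Z_N$. Hence the gaps of $\mathcal Z_N$ of non-vanishing length converge, locally, to the excursion intervals of $\mathcal X$.

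A component with $k$ vertices and $i$ surplus steps takes $(d-1)k+1-i$ steps to explore. By Lemma~\ref{l:active}, the sizes of the components completed in $O(N^{2/3})$ steps, divided by $N^{2/3}$, thus converge to the corresponding excursion lengths divided by $d-1$. By the definitions of $\mathfrak a$ and $\mathfrak b$ and Brownian scaling,
\[\big(\mathcal X((d-1)\mathfrak au)\big)_{u\ge0}\overset{\text{law}}=\frac{dm_1}{\mathfrak a}\Big(B(u)+\mathfrak b\theta u-\frac{u^2}2\Big)_{u\ge0}.\]
This identifies the limit.

It remains to show that, for each $\varepsilon>0$, all components with at least $\varepsilon N^{2/3}$ vertices are completed within $O_\PP(N^{2/3})$ steps. Let $\mathcal N$ be the number of these components. For $j\ge1$, let $O_j$ consist of the first $\lfloor jN^{1/3}\rfloor$ open vertices in the random order. Let $\tau_j$ be the step at which the last component meeting $O_j$ is completed. All roots used until then lie in $O_j$, so $\EE I_{\tau_j}\le CjN^{1/3}$. Since $-\underline{\mathcal X}(u)\to\infty$ as $u\to\infty$, it follows that $\tau_j=O_\PP(N^{2/3})$ for each fixed $j$.

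Given the graph and the field, each of the $\mathcal N$ components misses $O_j$ with probability at most $2e^{-\varepsilon j}$. So with probability at least $1-4e^{-\varepsilon j}$, at least half of them meet $O_j$, and then $\varepsilon N^{2/3}\mathcal N/2\le\tau_j$. Thus $\mathcal N=O_\PP(1)$. Consequently, the probability that all $\mathcal N$ components meet $O_j$ tends to one as $N\to\infty$ and then $j\to\infty$. On that event they are all completed by step $\tau_j$.

This proves the convergence conditionally on $\Omega_A$. Letting $A\to\infty$ completes the proof.
\end{proof}

\begin{remark}\label{r:open}
Three questions remain open. First, Theorem~\ref{t:crit} is stated under the joint law of graph and field. By Markov's inequality it implies that $|\C^{h_\star}_{\max}|$ is of order $N^{2/3}$ also conditionally on a typical graph, but we have not proved conditional convergence in law. Second, on deterministic graphs satisfying \eqref{A1} and \eqref{A2} we only know that $|\C^{h_\star}_{\max}|=o(N_n)$, by Theorem~\ref{t:super}(ii). Short cycles may well move the critical window by much more than $N_n^{-1/3}$, so an analogue of Theorem~\ref{t:crit} would presumably need a centring that depends on the graph. Third, we do not identify the best constants in \eqref{R1} and \eqref{R2}.
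\end{remark}

\end{document}
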